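\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fh}{\widehat{\mathcal{F}}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\veps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Sharp nonconcentration and the linearized geodesic flow]{Sharp nonconcentration of eigenfunctions under hypotheses on the linearized geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
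Blair recently bounded microlocal Kakeya-Nikodym averages of eigenfunctions in terms of the singular values of the linearized geodesic flow. This gave logarithmic gains in $L^p$ below the critical exponent $p_c$ on manifolds which may have conjugate points, and left the critical exponent open.

We strengthen his estimate so that it involves only one geodesic, counts only its returns, and holds on a time scale independent of the dimension. When the linearized flow grows exponentially, we obtain the optimal gain $(\log\lambda)^{-1/2}$ for all $2<p<p_c$. If maximally conjugate points are also excluded quantitatively, we obtain the same gain at $p_c$, in weak type form in general and in strong type form for partially hyperbolic flows. Finally, on an arbitrary closed manifold, we give necessary and sufficient conditions for Sogge's bounds to be improvable when $2<p\le p_c$.
\end{abstract}
\maketitle

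\section{Introduction}
Let $(M,g)$ be a closed, connected, smooth Riemannian manifold of dimension $d\ge2$, with Laplacian $\Delta_g\ge0$. For $\lambda\gg1$ and $T\ge1$ we write
\[
P=\sqrt{\Delta_g},\qquad h=\lambda^{-1},\qquad \Pi_{\lambda,T}=\mathbf 1_{[\lambda,\lambda+1/T]}(P),\qquad \Pi_\lambda=\Pi_{\lambda,\log\lambda}.
\]
Sogge \cite{So88} proved that for $2\le p\le\infty$,
\begin{equation}\label{sogge}
\|\Pi_{\lambda,1}\|_{2\to p}\lesssim\lambda^{\delta(p)},\qquad
\delta(p)=\max\Big\{\frac{d-1}2\Big(\frac12-\frac1p\Big),\ \frac{d-1}2-\frac dp\Big\}.
\end{equation}
The two branches meet at $p_c=\frac{2(d+1)}{d-1}$. The bound is attained on every manifold \cite{SoBook}. By cutting a unit window into pieces, one sees that $\Pi_\lambda$ can never gain uniformly more than $(\log\lambda)^{-1/2}$ over it.

Below $p_c$, the obstruction to a gain is measured by the Kakeya-Nikodym norm $\|f\|_{KN}$. This is the supremum of the $L^2$ norms of $f$ over the $h^{1/2}$-neighborhoods of unit geodesic segments. Blair and Sogge \cite[Theorem 1.1]{BS17} showed that if $\|f\|_2=1$ and $\|(h^2\Delta_g-1)^jf\|_2\lesssim h^j$ for $1\le j\le\lceil\frac d{d+1}+\frac{d-1}2\rceil$, then
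\begin{equation}\label{BS}
\|f\|_q\lesssim h^{-\delta(q)}\|f\|_{KN}^{p_c/q-1},\qquad \tfrac{2(d+2)}d<q<p_c .
\end{equation}

\subsection{Known logarithmic improvements}
For nonpositive curvature, gains were found by B\'erard \cite{Be} for $p=\infty$, by Hassell and Tacy \cite{HT} for $p>p_c$, and by Blair and Sogge \cite{BS18}, \cite{BS19} for $p\le p_c$. Huang and Sogge \cite{HS} obtained the sharp powers of $\log\lambda$. Very recently Zhang \cite{Zh} found the sharp powers for Riemannian products, for manifolds without conjugate points, and for Anosov geodesic flows.

For manifolds with conjugate points and no product structure, two results are closest to ours. Canzani and Galkowski \cite{CG} gain $(\log\lambda)^{-1/2}$ for $p>p_c$ when there are no maximally conjugate points. Blair \cite{Bl} bounds microlocal Kakeya-Nikodym averages when the linearized flow expands some directions. For partially hyperbolic flows, his theorem and \eqref{BS} give the gain $(\log\lambda)^{-(p_c/p-1)/2}$ in the range of \eqref{BS}. This exponent vanishes at $p_c$, and he raises the problem of finding sufficient conditions there.

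\subsection{Hypotheses and main theorems}
Put $n=d-1$, and let $\kappa_t$ be the geodesic flow on the unit tangent bundle $SM$. The normal Jacobi fields along the geodesic through $\rho\in SM$ form a symplectic space $\mathbf W_\rho$ of dimension $2n$. Those which vanish at the base point of $\rho$ form the vertical Lagrangian subspace $V_\rho$. In a parallel orthonormal frame, $d\kappa_t:\mathbf W_\rho\to\mathbf W_{\kappa_t\rho}$ is a symplectic matrix
\[
\F_t(\rho)=\begin{bmatrix}A_t&B_t\\C_t&D_t\end{bmatrix},
\]
acting on the pairs $(J,J')$. Conjugate points are the zeros of $\det B_t$, and maximally conjugate points are the zeros of $B_t$. For a symplectic matrix $\F$ with singular values $\sigma_1\ge\dots\ge\sigma_{2n}$, set
\[
\vartheta(\F)=\prod_{j=1}^{n}(\sigma_j+\sigma_j^{-1})\ge\|\F\|.
\]

Let $\tilde\gamma$ be a short geodesic segment through $\rho$, with Fermi coordinates $(y,s)\in\RR^n\times\RR$ and dual variables $(\eta',\eta_d)$. As in \cite{Bl}, $Q_{h,\tilde\gamma}$ is the standard semiclassical quantization, cut off to the chart, of a symbol $q$ supported where $|(y,s)|+|\eta-e_d|\ll1$ and satisfying
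\[
|\partial_{y,\eta'}^\alpha\partial_{s,\eta_d}^\beta q|\lesssim_{\alpha,\beta,k}h^{-|\alpha|/2}\big(1+h^{-1/2}|(y,\eta')|\big)^{-k}\quad\text{for all }\alpha,\beta,k.
\]
Fix $\chi\in\Sw(\RR)$ with $\hat\chi$ supported in $(-\frac12,\frac12)$.

\begin{theorem}\label{T:KN}
Let $\epsilon>0$, and suppose that $T\ge1$ satisfies
\begin{equation}\label{time}
\int_0^T\|\F_t(\rho)\|^3\,dt\le h^{-\frac12+\epsilon}.
\end{equation}
Let $\mathcal R$ be the set of $t\in[0,T]$ within distance $1$ of some $t'$ with $\dist(\kappa_{t'}\rho,\rho)\le h^{1/5}$. Then, uniformly in $\rho$, $T$ and $h$,
\[
\|Q_{h,\tilde\gamma}\,\chi(T(\lambda-P))\|_{2\to2}^2\lesssim_\epsilon\frac1T\int_{\mathcal R}\vartheta(\F_t(\rho))^{-1/2}\,dt .
\]
\end{theorem}

\begin{remark}
Theorems 1.1 and 1.2 of \cite{Bl} integrate over all of $[0,T]$. They use a lower bound for $\vartheta(\F_t)$ and an upper bound $\mu(t)$ for $\|\F_t\|$ which are uniform on an invariant set, and their time scales satisfy $\mu(T)^{2d+9}\le h^{-1/2}$. Theorem \ref{T:KN} contains the first of them. It contains the second whenever $\mu(t)\gtrsim t^{1/9}$, which covers all the examples in that work. For nondegenerate integrable flows, where $\|\F_t\|\approx t$ and $\vartheta(\F_t)\approx t^{n}$, we may take $T=h^{-1/8+\epsilon}$. The resulting bound on the norm improves from $h^{1/108}$ to $h^{1/32-\epsilon}$ if $d=2$, and from $h^{1/(8d+40)}$ to $h^{1/16-\epsilon}$ if $d\ge4$. We do not claim that \eqref{time} is the longest possible time scale.
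\end{remark}

For the $L^p$ bounds we use two hypotheses, each uniform in $\rho\in SM$:
\begin{align}
\|\F_t(\rho)\|&\gtrsim e^{\nu t}&&\text{for some $\nu>0$ and all $t\ge0$},\tag{E}\label{E}\\
\|B_t(\rho)\|&\ge e^{-C_0t}&&\text{for some $C_0,t_0>0$ and all $t\ge t_0$}.\tag{N}\label{N}
\end{align}
The first is the exponential growth condition of \cite{Bl}. The second follows from the hypothesis of \cite{CG}; see \S\ref{SS:ex}. We call the flow \emph{partially hyperbolic} if there is a continuous invariant splitting $\mathbf W=E^u\oplus E^c\oplus E^s$ into nonzero bundles and $0\le\nu_c<\nu$ such that, for $t\ge0$,
\[
\|\F_t|_{E^s}\|+\|\F_{-t}|_{E^u}\|\lesssim e^{-\nu t},\qquad \|\F_{\pm t}|_{E^c}\|\lesssim e^{\nu_ct}.
\]
Such flows satisfy \eqref{E}.

\begin{theorem}\label{T:Lp}
Assume \eqref{E}.
\begin{enumerate}
\item[(a)] We have $\|\Pi_\lambda f\|_{KN}\lesssim(\log\lambda)^{-1/2}\|f\|_2$, and for every $2<p<p_c$,
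\begin{equation}\label{sharp}
\|\Pi_\lambda\|_{2\to p}\lesssim_p\lambda^{\delta(p)}(\log\lambda)^{-1/2}.
\end{equation}
\item[(b)] If \eqref{N} also holds, then
\[
\|\Pi_\lambda\|_{L^2\to L^{p_c,\infty}}\lesssim\frac{\lambda^{1/p_c}}{\sqrt{\log\lambda}},\qquad
\|\Pi_\lambda\|_{2\to p_c}\lesssim\frac{\lambda^{1/p_c}(\log\log\lambda)^{1/p_c}}{\sqrt{\log\lambda}}.
\]
\item[(c)] Suppose that the flow is partially hyperbolic and \eqref{N} holds, or that $\|B_t\|\gtrsim e^{\nu t}$ uniformly for large $t$. Then \eqref{sharp} holds for all $2<p\le\infty$.
\end{enumerate}
\end{theorem}

The exponent $\frac12$ is optimal throughout. Part (c) applies to a nonempty $C^2$-open set of metrics with conjugate points (\S\ref{SS:ex}). It also contains the Anosov case, which is due to Zhang \cite{Zh}, and the range $p>p_c$, which is essentially due to \cite{CG}.

Our last theorem has no dynamical hypothesis. Say that \eqref{sogge} is \emph{improvable} at $p$ if $\|\Pi_{\lambda,T(\lambda)}\|_{2\to p}=o(\lambda^{\delta(p)})$ whenever $T(\lambda)\to\infty$. Call a closed geodesic \emph{stable} if the powers of its linear Poincar\'e map are bounded. Call it \emph{focally stable} if, for some $\rho$ on it and some period $\ell>0$ (not necessarily minimal), $d\kappa_\ell$ preserves $V_\rho$ and the powers $(d\kappa_\ell|_{V_\rho})^k$, $k\in\mathbb Z$, are bounded.

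\begin{theorem}\label{T:iff}
\leavevmode
\begin{enumerate}
\item[(a)] Let $2<p<p_c$. Then \eqref{sogge} is improvable at $p$ if and only if there is no stable closed geodesic. This is also equivalent to $\|\Pi_{\lambda,T(\lambda)}\|_{L^2\to KN}\to0$ whenever $T(\lambda)\to\infty$.
\item[(b)] The bound \eqref{sogge} is improvable at $p_c$ if and only if it is improvable at $p=\infty$ and no closed geodesic is stable or focally stable.
\end{enumerate}
\end{theorem}

That stable closed geodesics carry concentrated quasimodes is classical \cite{Ra}. Sogge \cite[\S4]{So11} suggested that on surfaces they should be the only source of maximal concentration along geodesics. Improvability at $p=\infty$ holds, for instance, if the geodesic loops at each point have measure zero \cite{SZ}.

\begin{remark}
We do not know whether \eqref{N} can be dropped from Theorem \ref{T:Lp}, or whether the factor $\log\log\lambda$ in (b) is needed. Under \eqref{E} every Poincar\'e map has an eigenvalue off the unit circle. Hence Theorem \ref{T:iff} shows that under \eqref{E} alone, \eqref{sogge} is improvable at $p_c$ exactly when it is improvable at $\infty$.
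\end{remark}

\subsection{Notation}
The letters $c,C$ denote small and large positive constants, and $\langle x\rangle=(1+|x|^2)^{1/2}$. An error is \emph{negligible} if it can be made $O(h^J)$ in $L^2$ for any given $J$. We fix $r_0<1/10$ much smaller than the injectivity radius. The first two derivatives of $\kappa_t$ are $O(e^{C|t|})$. The constant $c_0$ in the time scale $c_0|\log h|$ is chosen last, so that the finitely many factors $e^{C|t|}$ which we meet are at most $h^{-1/1000}$.

\section{Outline of the proofs of the main theorems}\label{S:outline}
\subsection{Quasimodes and wave packets}
Let $U_t=e^{-it(P-\lambda)}$ and $\Sigma=\chi_0(P-\lambda)$. Here $\chi_0\in\Sw(\RR)$ is real and even, has no zero in $[-1,1]$, and has Fourier transform supported in $(-r_0,r_0)$. We use $\Psi$ for either the identity or a semiclassical pseudodifferential operator with a fixed symbol in $C_c^\infty(T^*M)$.

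A \emph{quasimode} is a function with $\|(h^2\Delta_g-1)^jf\|_2\lesssim_jh^j$ for all $j\ge0$. An example is $\Psi\Sigma F$ with $\|F\|_2\le1$. We need three local estimates:
\begin{gather}
\|\Psi\Sigma F\|_{L^{p_c,2}}\lesssim h^{-1/p_c}\|F\|_2,\label{lorentz}\\
|(\Psi\Sigma^2\Psi^*)(x,x')|\lesssim(h\dist(x,x'))^{-n/2},\label{kernel}\\
\|(h\nabla)^kf\|_{L^2(B(x,r))}\lesssim_kr^{1/2}\qquad\text{for quasimodes $f$ and }r\ge h.\label{ball}
\end{gather}
The first is due to Bak and Seeger \cite[Corollary 1.3]{BaS}. The second follows from the short time parametrix \cite[Chapter 5]{SoBook}. For the third, a microlocal partition of unity reduces $f$, up to $O(h)$, to solutions of first order evolution equations in one of the coordinates $x_j$. These are bounded in $L^\infty_{x_j}L^2$; see \cite[\S2.1]{BS17}.

Let $\rho=(x_0,\omega_0)\in SM$ and $1\le N\le h^{-1/2}$. A \emph{packet at $\rho$ of scale $N$} is a function supported in $B(x_0,r_0)$ which in normal coordinates at $x_0$ has the form
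\[
e(x)=w^{-\frac{d+1}2}e^{i\omega_0\cdot x/h}u(x/w),\qquad w=h^{1/2}/N .
\]
The profile $u$ ranges over a bounded subset of $\Sw(\RR^d)$, and all estimates are uniform on such sets. In particular, $N$ matters only up to a constant factor. The frequencies of $e$ spread over the angle $\theta=h/w=Nh^{1/2}$. Since $w^2\le h$, Taylor's formula shows that we get the same class from any chart with bounded transition maps. By \eqref{ball} and duality,
\[
\|\Sigma e\|_2\lesssim1 .
\]
Up to a negligible error, $\Psi^*e$ is a packet with the same $\rho$ and $N$. It is negligible if $N\le h^{-1/10}$ and $\rho$ stays away from the wave front set of $\Psi$.

\subsection{Matrix elements}
Put $S_N=\operatorname{diag}(N^{-1}I,NI)$. Then
\begin{equation}\label{rescaled}
S_{N'}^{-1}\F S_N=\begin{bmatrix}\frac{N'}NA&NN'B\\[2pt] \frac1{NN'}C&\frac N{N'}D\end{bmatrix},\qquad
\|S_{N'}^{-1}\F S_N\|\ge\max\Big\{\frac{\|\F\|}{NN'},\,NN'\|B\|\Big\}.
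\end{equation}
In the next two propositions, $e,e'$ are packets at $\rho,\rho'$ of scales $N,N'$.

\begin{proposition}\label{P:lin}
Suppose that $\mathcal J$ is an interval containing $[-1,1]$ and $[t-1,t+1]$, and that for some $\epsilon>0$
\begin{equation}\label{timeN}
N^3\int_{\mathcal J}\|\F_\tau(\rho)\|^3\,d\tau\lesssim h^{-\frac12+\epsilon}.
\end{equation}
Then
\[
|\ip{U_t\Sigma e}{\Sigma e'}|\lesssim\int_{|\tau-t|\le2r_0}|\ip{U_\tau e}{e'}|\,d\tau\lesssim h+\sup_{|\tau-t|\le2r_0}\vartheta\big(S_{N'}^{-1}\F_\tau(\rho)S_N\big)^{-1/2}.
\]
If $N'\le h^{-1/10}$, the supremum may be restricted to those $\tau$ with $\dist(\kappa_\tau\rho,\rho')\le h^{1/4}$.
\end{proposition}

Note that \eqref{timeN} is automatic if $N\le h^{-1/10}$ and $|t|\le c_0|\log h|$.

\begin{proposition}\label{P:wide}
Assume \eqref{N}. If $N\ge h^{-1/10}$ and $t_0+1\le|t|\le c_0|\log h|$, then $|\ip{U_t\Sigma e}{\Sigma e'}|\lesssim h^{1/200}$.
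\end{proposition}

\subsection{Decomposition into packets}
For $N>0$ let $\alpha_N=h^{-n/4}N^{n/2}$ and $v_N=h^{n/2}N^{-n-2}$. These are the height and volume of a Knapp example of angle $Nh^{1/2}$, and $\alpha_N^{p_c}v_N=h^{-1}$. Define the norms
\[
m_N(f)=\frac1{\alpha_Nv_N}\sup_{|X|\le v_N}\int_X|f|.
\]
Hardy's and H\"older's inequalities give, for $2<q<p_c$,
\begin{equation}\label{mN}
h\|f\|_{p_c}^{p_c}\approx\int_0^\infty m_N(f)^{p_c}\frac{dN}N,\qquad
m_N(f)\le N^{(n+2)(\frac1q-\frac1{p_c})}h^{\delta(q)}\|f\|_q .
\end{equation}
Also $h^{1/p_c}\|f\|_{L^{p_c,\infty}}\approx\sup_Nm_N(f)$, and \eqref{lorentz} says that $\int m_N(\Psi\Sigma F)^2\,dN/N\lesssim\|F\|_2^2$.

We let $\tn F$ be any one of the seminorms
\begin{equation}\label{seminorms}
\|\Sigma F\|_{KN},\qquad h^{\delta(q)}\|\Sigma F\|_q\quad(2<q<p_c),\qquad
\Big(\int_{N_1}^{N_2}m_N(\Psi\Sigma F)^{p_c}\frac{dN}N\Big)^{1/p_c}.
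\end{equation}
In the last, $1\le N_1\le h^{-1/2}$ and $N_1\le N_2\le\infty$. For the first two we set $N_1=N_2=1$ and $\Psi=I$. Let $\mathcal K$ be the set of $G\in L^2$ with $|\ip FG|\le\tn F$ for all $F$. It is bounded in $L^2$.

\begin{proposition}\label{P:atom}
There are $C_1\ge1$ and a bounded set of profiles, independent of $N_1,N_2$, with the following property. If $h^{1/C_1}\le\veps\le1$, each $G\in\mathcal K$ can be written as
\[
G=G'+\sum_{i=1}^Jc_i\Sigma e_i,\qquad\|G'\|_2\lesssim\veps,\qquad J+\sum|c_i|\lesssim\veps^{-C_1},
\]
where the $e_i$ are packets with scales in $[N_1,N_2\veps^{-C_1}]$. Those of scale at most $h^{-1/10}$ may be taken at points in any fixed neighborhood of the wave front set of $\Psi$.
\end{proposition}

This is an analogue of the refined Strichartz inequalities (see e.g. \cite{BV}). To see how it is used, majorize $\mathbf 1_{[0,1]}$ by a nonnegative Schwartz function with Fourier transform supported in $(-1,1)$. This gives
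\begin{equation}\label{TT}
\|\Pi_{\lambda,T}G\|_2^2\lesssim\frac1T\int_0^T|\ip{U_tG}G|\,dt .
\end{equation}
A normalized $f$ in the range of $\Pi_{\lambda,T}$ equals $\Sigma F$, with $F$ in the same range and $\|F\|_2\lesssim1$. Since $\tn F=\sup_{\mathcal K}|\ip FG|$, we get $\tn F\lesssim T^{-1/2}$ as soon as
\begin{equation}\label{goal}
\int_0^T|\ip{U_tG}G|\,dt\lesssim1\qquad\text{for all }G\in\mathcal K.
\end{equation}
On the other hand, Proposition \ref{P:atom} gives
\begin{equation}\label{transfer}
|\ip{U_tG}G|\lesssim\veps+\veps^{-2C_1}\sup|\ip{U_t\Sigma e}{\Sigma e'}|,
\end{equation}
with the supremum over the packets allowed there. We are free to choose $\veps$ depending on $t$. Exponential decay between packets therefore passes to $G$, and the poor exponents in Proposition \ref{P:atom} cost nothing.

\subsection{Outline of the work}
Linear algebra and examples are in \S\ref{S:lin}, and \S\ref{S:par} constructs the evolution of a packet. In \S\ref{S:me} we prove Propositions \ref{P:lin} and \ref{P:wide} and Theorem \ref{T:KN}. Proposition \ref{P:atom} is proved in \S\ref{S:inv}, Theorem \ref{T:Lp} in \S\ref{S:Lp}, and Theorem \ref{T:iff} in \S\ref{S:iff}.

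\section{Singular values and examples}\label{S:lin}
\subsection{Metaplectic operators}
For symplectic $\F$, let $\Fh$ be the unitary operator on $L^2(\RR^n)$ determined up to a phase by $\Fh^{-1}(z,D_z)\Fh=\F(z,D_z)$. For example, $\widehat S_Nu=N^{n/2}u(N\,\cdot)$. The following is a form of the dispersive estimate in \cite{CNT}.

\begin{lemma}\label{L:meta}
If $u,u'$ lie in a bounded subset of $\Sw(\RR^n)$ and $\mathcal T$ is any phase space translation, then $|\ip{\Fh u}{\mathcal Tu'}|\lesssim\vartheta(\F)^{-1/2}$.
\end{lemma}
\begin{proof}
Write $\F=O_1\operatorname{diag}(\sigma_1,\dots,\sigma_n,\sigma_1^{-1},\dots,\sigma_n^{-1})O_2$ with $O_1,O_2$ orthogonal and symplectic. The operators $\widehat O_j$ act boundedly on $\Sw$, uniformly by compactness, and conjugate translations to translations. So we may assume that $\F$ is diagonal. Then $\|\Fh u\|_\infty=(\sigma_1\cdots\sigma_n)^{-1/2}\|u\|_\infty$, while $\|\mathcal Tu'\|_1=\|u'\|_1$.
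\end{proof}

\subsection{Partially hyperbolic flows}
Since the symplectic form is invariant, $E^u$ and $E^s$ are isotropic and symplectically orthogonal to $E^c$. Hence they have the same dimension, which is less than $n$. Consider the open sets
\[
\mathcal O_+=\{\rho:V_\rho\not\subset E^c\oplus E^s\},\qquad\mathcal O_-=\{\rho:V_\rho\not\subset E^c\oplus E^u\}.
\]
They cover $SM$. Otherwise $V_\rho\subset E^c$ for some $\rho$. Then $E^u$ is orthogonal to the Lagrangian $V_\rho$, which gives the contradiction $E^u\subset V_\rho\subset E^c$.

\begin{lemma}\label{L:PH}
For $\rho$ in a compact subset of $\mathcal O_\pm$, $t\ge0$, and all $N,N'\ge1$,
\[
\|S_{N'}^{-1}\F_{\pm t}(\rho)S_N\|\gtrsim e^{(\nu-\nu_c)t/2}.
\]
\end{lemma}
\begin{proof}
By symmetry we treat $\mathcal O_+$. Let $K$ be the left side. A symplectic matrix has the same norm as its inverse. So for vertical unit vectors $v$ at $\rho$ and $v'$ at $\kappa_t\rho$,
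\[
|\F_tv|\le KN'/N,\qquad|\F_t^{-1}v'|\le KN/N'.
\]
Choose $v$ with $E^u$ component of size $\gtrsim1$, so that $|\F_tv|\gtrsim e^{\nu t}$. Since $\dim E^u<n$, we can choose $v'\in E^c\oplus E^s$, so that $|\F_t^{-1}v'|\gtrsim e^{-\nu_ct}$. Now multiply the two inequalities.
\end{proof}

\subsection{Examples}\label{SS:ex}
The hypothesis of \cite[Theorem 1]{CG}, imposed on all of $M$, says that for some $a>0$ and all large $t$, no geodesic has $n$ conjugate points, counted with multiplicity, within $a^{-1}e^{-at}$ of time $t$. This implies \eqref{N}. Indeed, suppose $\|B_t\|<e^{-C_0t}$ with $C_0$ large. Then $D_t$ is invertible, and the symmetric matrix $Y=BD^{-1}$ has norm at most $e^{-C_0t/2}$ at time $t$. It solves $Y'=I+YRY$, where $R$ is the curvature matrix. So it passes from negative to positive definite within $O(e^{-C_0t/2})$ of $t$, which produces $n$ conjugate points.

Next let the flow be partially hyperbolic or Anosov, and suppose that $E^u\cap V=0$ everywhere. Reversing geodesics gives $E^s\cap V=0$. Since $V\subset E^c\oplus E^s$ would force $E^s\subset V$, we have $\mathcal O_+=SM$. Vectors in $E^u$ have horizontal parts comparable to their length, so $\|B_t\|\gtrsim e^{\nu t}$ for large $t$, and Theorem \ref{T:Lp}(c) applies. This argument only needs the splitting to be dominated and $E^u$ to be uniformly expanded.

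The condition $E^u\cap V=0$ persists under $C^2$-small changes of the metric. It holds when there are no conjugate points, because a nonzero normal Jacobi field with a zero is then unbounded in both directions \cite{Eb}. This includes Anosov flows \cite{Kl}. Partially hyperbolic, non-Anosov geodesic flows were first constructed in \cite{CP}, and \cite{JPR} gives examples on the boundary of the set of Anosov metrics. These have no conjugate points, but by \cite{Ru} they are $C^2$ limits of metrics which do. Thus Theorem \ref{T:Lp}(c) holds on a nonempty open set of metrics with conjugate points.

\section{The parametrix}\label{S:par}
We adapt the expansions of Hagedorn \cite{Ha} and Combescure and Robert \cite{CR} to Fermi coordinates $(y,s)$ along the whole geodesic through $\rho$. These form a chart on each set $|y|,|s-t|<20r_0$, in which the metric has uniformly bounded derivatives and
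\[
g^{jk}=\delta^{jk}+O(|y|^2),\qquad g^{dd}=1+R(s)y\cdot y+O(|y|^3).
\]
Put $z=(z',z_d)=h^{-1/2}(y,s-t)$ and $H(t)=\frac12(|D_{z'}|^2+R(t)z'\cdot z')$. The propagator of $D_t+H(t)$ is $\Fh_t$, acting in $z'$. Let $\mathcal D_Nu=N^{d/2}u(N\,\cdot)$, and let $\psi$ be a cutoff equal to $1$ for $|(y,s-t)|\le2r_0$.

\begin{proposition}\label{P:par}
Let $e$ be a packet at $\rho$ of scale $N$, with profile $u$ in Fermi coordinates, and assume \eqref{timeN}. For $t\in\mathcal J$, up to a negligible error,
\begin{equation}\label{ansatz}
e^{-itP}e=v(t):=h^{-\frac{d+1}4}N^{\frac12}e^{i(s-t)/h}\,\psi\,(\Fh_t\mathcal D_Nb_t)(z),
\end{equation}
where $b_t=u+O(h^\epsilon)$ in $\Sw(\RR^d)$. For any $\epsilon'>0$, $v(t)$ is concentrated in position and semiclassical frequency within $h^{1/2-\epsilon'}N\|\F_t\|$ of $\kappa_t\rho$, up to a negligible error.
\end{proposition}
\begin{proof}
Set $\Lambda(t)=N\|\F_t\|$ and $I=\int_{\mathcal J}\Lambda^3$. Since $\Lambda$ changes by a bounded factor on unit intervals, $\Lambda^3\lesssim I$. By hypothesis $h^{1/2}I\lesssim h^\epsilon$, so $\Lambda\lesssim h^{-1/6}$ and $|\mathcal J|\lesssim h^{-1/2}$.

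Assign the weight $|\alpha|+|\beta|+2k$ to $z^\alpha D_z^\beta D_t^k$. Conjugate $\Box=\partial_t^2+\Delta_g$ by $e^{i(s-t)/h}$ and pass to the variables $(t,z)$. The term $\frac h2(\partial_t^2-\partial_s^2)$ becomes $D_t-h^{1/2}\partial_{z_d}\partial_t+\frac h2\partial_t^2$. In the other terms, $h\partial_{(y,s)}$ becomes $ie_d+h^{1/2}\partial_z$. Taylor expansion of the coefficients at $(0,t)$ gives
\[
\tfrac h2e^{-i(s-t)/h}\,\Box\, e^{i(s-t)/h}=D_t+H(t)+\sum_{l=1}^{J+1}h^{l/2}L_l .
\]
Here $L_l$ is a sum of monomials of weight at most $l+2$. The coefficients are functions of $t$ with bounded derivatives, except in the remainder $L_{J+1}$, where they also depend smoothly on $h^{1/2}z$.

Conjugation by $\Fh_t\mathcal D_N$ turns $z$ and $D_z$ into linear forms whose coefficients, with all their $t$-derivatives, are $O(\Lambda)$. It turns $D_t$ into $D_t$ plus a quadratic form with coefficients $O(\Lambda^2)$, and it turns $D_t+H$ into $D_t$. Let $\tilde L_l$ be the conjugate of $L_l$. Take $b_t=\sum_{j=0}^Jh^{j/2}b^j_t$, where $b^0=u$ and
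\[
D_tb^j=-\sum_{l=1}^j\tilde L_lb^{j-l},\qquad b^j_0=0\qquad(j\ge1).
\]
We claim that every Schwartz seminorm of $\partial_t^kb^j$ is $O(\Lambda^{2k}I^j)$. If this holds for smaller $j$, then $\partial_t^k\tilde L_lb^{j-l}=O(\Lambda^{2k+l+2}I^{j-l})$. The claim follows from $\int_{\mathcal J}\Lambda^{l+2}\lesssim I^l$ when $k=0$, and from $\Lambda^l\lesssim I^l$ when $k\ge1$.

This proves that $b_t=u+O(h^\epsilon)$. It also gives $\|z^\alpha D_z^\beta\Fh_t\mathcal D_Nb_t\|_2\lesssim\Lambda^{|\alpha|+|\beta|}$, which yields the concentration statement and shows that derivatives of $\psi$ contribute negligibly. The terms which do not cancel in $\Box v$ have $j+l>J$, and they carry a factor $h^{(j+l)/2}\Lambda^{l+2}I^j\lesssim h^{\epsilon J}$. Hence for each $k$,
\[
\|(hD_t)^k(e^{it/h}\Box v)\|_2\lesssim h^{\epsilon J-C}.
\]

It remains to pass to the half-wave equation. The function $F=e^{it/h}(hD_t+hP)v$ satisfies
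\[
F=(1+hP)^{-1}\big(hD_tF+h^2e^{it/h}\Box v\big).
\]
Each application of $hD_t$ to $e^{it/h}v$, or to its spatial derivatives, gains a factor $h^{1/2}\Lambda+h\Lambda^2\lesssim h^{1/3}$. Iterating the identity $k$ times therefore gives $\|F\|_2\lesssim h^{k/3-C}+h^{\epsilon J-C}$. Since $v(0)=e$, Duhamel's formula proves \eqref{ansatz} for large $k$ and $J$.
\end{proof}

\section{Matrix elements}\label{S:me}
\subsection{Proof of Proposition \ref{P:lin}}
The first inequality holds because $\widehat{\chi_0^2}$ is supported in $(-2r_0,2r_0)$. For the second we replace $e^{-i\tau P}e$ by $v(\tau)$. The last assertion of the proposition follows from the concentration of $v(\tau)$ and $e'$. We may assume that the base point of $\rho'$ lies well inside the Fermi chart centered at time $t$, since otherwise the pairing is negligible. Let $s'$ be its longitudinal coordinate, and write $w'=h^{1/2}/N'$.

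Fix $s$ and rescale $y=h^{1/2}z'$ unitarily. The slice of $v(\tau)$ is
\[
w^{-1}\langle(s-\tau)/w\rangle^{-2}\,\Fh_\tau\widehat S_Nu_1,
\]
and the slice of $e'$, multiplied by $\psi$ and the volume density, is
\[
(w')^{-1}\langle(s-s')/w'\rangle^{-2}\,\mathcal T\widehat S_{N'}u_2 .
\]
Here $u_1,u_2$ are bounded in $\Sw(\RR^n)$ and $\mathcal T$ is a phase space translation. Lemma \ref{L:meta} gives
\[
|\ip{v(\tau)}{e'}|\lesssim\vartheta(S_{N'}^{-1}\F_\tau S_N)^{-1/2}\int\frac{ds}{ww'\langle(s-\tau)/w\rangle^2\langle(s-s')/w'\rangle^2}.
\]
The last integral has a bounded integral in $\tau$.\qed

\subsection{Proof of Theorem \ref{T:KN}}
Let $f=\chi(T(\lambda-P))F$ with $\|F\|_2=1$, and let $f_1$ be $f$ cut off to the chart. Take $\beta=\beta_0(h^{-1/2}(\eta_d-1))$, where $\beta_0\in C_c^\infty$ equals $1$ near $0$. Then
\[
q(1-\beta)=h^{-1/2}q_1\cdot(\eta_d^2-1),
\]
where $q_1$ loses at most $h^{-1/2}$ per derivative and decays rapidly in $h^{-1/2}(y,\eta')$. Since $f$ is a quasimode,
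\[
((hD_s)^2-1)f_1=-|hD_y|^2f_1+\sum y_jy_kG_{jk}+O_{L^2}(h),\qquad\|G_{jk}\|_2\lesssim1 .
\]
By the Calder\'on-Vaillancourt theorem, $\Op(q_1)|hD_y|^2$ and $\Op(q_1)y_jy_k$ have norm $O(h)$. Thus $\|\Op(q(1-\beta))f_1\|_2\lesssim h^{1/2}$.

The value of $\Op(q\beta)f_1$ at $(y,s)$ is $h^{-n/4}\langle h^{-1/2}y\rangle^{-d}\ip fe$, for some packet $e$ of scale $1$ at $\kappa_s\rho$. Taking the supremum over these packets,
\[
\|Q_{h,\tilde\gamma}f\|_2^2\lesssim h+\sup_e\ip{|\chi|^2(T(\lambda-P))e}e\lesssim h+\sup_e\frac1T\int_0^T|\ip{U_te}e|\,dt .
\]
Now apply Proposition \ref{P:lin} with $e'=e$. Shifting the initial or final time by $O(1)$ changes singular values and distances by bounded factors. We obtain the stated bound with an additional term $O(h)$. This is absorbed, because $[0,1]\subset\mathcal R$ and $T\le h^{-1/2}$.\qed

\subsection{Packets of large angle}
Here we sort directions according to whether they reach a given point, as in \cite{CG}. Write $\rho=(x_0,\omega_0)$, $\theta=Nh^{1/2}$ and $\theta'=N'h^{1/2}$, and let $x'$ be the base point of $\rho'$.

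\begin{lemma}\label{L:wide}
Let $N\ge h^{-1/10}$, $|t|\le c_0|\log h|$ and $L\ge1$. Let $Z$ be the set of $\omega\in S_{x_0}M$ such that, for some $\tau$ with $|\tau-t|\le2r_0$, the vector $\kappa_\tau(x_0,\omega)$ has base point within $h^{0.42}$ of $x'$ and lies within $CL\theta'+h^{0.42}$ of $\rho'$. Then
\[
|\ip{U_t\Sigma e}{\Sigma e'}|\lesssim L^{-1}+h^{1/4}+\Big(\theta^{-n}\int_Z\langle(\omega-\omega_0)/\theta\rangle^{-2d}\,d\omega\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Cutting off the Fourier transform of the profile of $e'$ at radius $L$ changes $e'$ by $L^{-1}$ times a packet. So we may assume that $e'$ is concentrated in frequency within $O(L\theta')$ of $\rho'$.

Work in normal coordinates at $x_0$, and let $\psi_h$ be a cutoff to $|x|\lesssim h^{1/2}$. As $w\le h^{0.6}$, the difference $e-\psi_he$ is negligible. Let
\[
\Omega=\{\xi:\tfrac12\le|\xi|\le2,\ \xi/|\xi|\notin Z\}.
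\]
The function $\psi_h\mathbf 1_\Omega(hD)e$ is a superposition, of polynomially bounded total mass, of the functions $\psi_he^{ix\cdot\xi/h}$ with $\xi\in\Omega$. These are multiples of packets of scale $1$ for the parameter $h/|\xi|$. By Proposition \ref{P:par}, they stay concentrated within $h^{0.45}$ of their trajectories. Their contribution is therefore negligible.

It remains to bound $\|\Sigma e_1\|_2$ for $e_1=\psi_h\mathbf 1_{\Omega^c}(hD)e$. Let $f=\Sigma F$ with $\|F\|_2=1$, and $f_1=\psi_hf\sqrt{\det g}$. By \eqref{ball} and $g^{jk}=\delta^{jk}+O(|x|^2)$,
\[
\|f_1\|_2+h^{-1/2}\|(|hD|^2-1)f_1\|_2\lesssim h^{1/4}.
\]
The unitary semiclassical Fourier transform of $e$ satisfies $|\hat e|^2\lesssim h^{-1}\theta^{-n}\langle(\xi-\omega_0)/\theta\rangle^{-2d}$, and $\|e\|_2^2\lesssim h^{-1}$. By Cauchy-Schwarz,
\[
|\ip f{e_1}|^2\lesssim h^{1/2}\int_{\Omega^c}\frac{|\hat e(\xi)|^2\,d\xi}{1+h^{-1}(|\xi|^2-1)^2}
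\lesssim h^{1/2}+\theta^{-n}\int_Z\langle(\omega-\omega_0)/\theta\rangle^{-2d}\,d\omega.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:wide}]
Take $L=h^{-1}$, and consider a cap of radius $h^{0.4}$ in $S_{x_0}M$ which meets $Z$. Use Fermi coordinates near time $t$ along its central geodesic, and write $x'=(y',s')$. If the central direction is displaced by $v$, the new geodesic is located at time $\tau$ at
\[
(B_\tau v,\tau)+O(e^{C|t|}|v|^2).
\]
For a direction in $Z$ this forces $|\tau-s'|\lesssim h^{0.42}$, and then $|B_{s'}v-y'|\lesssim h^{0.42}$. Thus $v$ lies in a slab, and
\begin{equation}\label{slab}
Z\text{ occupies a fraction }O\big(h^{0.02}/\|B_{s'}\|\big)\text{ of the cap}.
\end{equation}
By \eqref{N}, which also holds for negative times since $\|B_{-t}(\rho)\|=\|B_t(\kappa_{-t}\rho)\|$, this fraction is $O(h^{0.01})$. The weight in Lemma \ref{L:wide} is essentially constant on such caps, because $\theta\ge h^{0.4}$. The proposition follows.
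\end{proof}

\section{Decomposition into packets}\label{S:inv}
Write $[f]_N=\sup|\ip fe|$, the supremum being over all packets of scale $N$ with profiles in a suitable fixed bounded set.

\subsection{Estimates on rescaled manifolds}
The next two lemmas concern the metrics $g_r=r^{-2}g$, $0<r\le1$. Norms, quasimodes and packets refer to $g_r$ and a parameter $\hbar\le1$, and the constants are independent of $r$.

\begin{lemma}\label{L:BS}
Let $\frac{2(d+2)}d<q<p_c$. If $f$ is a quasimode supported in a ball of radius $r_0$, or any quasimode when $r=1$, then $\hbar^{\delta(q)}\|f\|_q\lesssim(\|f\|_{KN}+\hbar)^c$.
\end{lemma}
\begin{proof}
For $r=1$, apply \eqref{BS} to the normalization of $f+ae^{i\phi/\hbar}$. Here $a$ is a fixed bump function of large $L^2$ norm and $|d\phi|=1$ on its support. The added term is a quasimode, is bounded in $L^q$, and has $KN$ norm $O(\hbar^{n/4})$.

Uniformity in $r$ follows from this case. Suppose the ratio of the two sides tends to infinity along a sequence $(r_j,\hbar_j,f_j)$. Then $r_j\to0$. After passing to a subsequence, $r_j\le2^{-j^2}$ and the ratio exceeds $2^{j^2}$. In normal coordinates on a ball of radius $3$ around the support of $f_j$, the metric $g_{r_j}$ is Euclidean up to $O(r_j)$ in every $C^k$. Shrink the $j$-th ball by the factor $2^{-j}$, and glue these metrics, with cutoffs, into disjoint balls of a flat torus. The resulting metric is smooth, since $2^{jk}r_j\to0$ for each $k$.

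Transplant $f_j$ to the torus, with parameter $2^{-j}\hbar_j$. This costs at most a factor $2^{Cj}$ in each of the finitely many norms involved. In particular, the part of a tube on the torus which meets the support is covered by $2^{Cj}$ of the original tubes. This contradicts the case $r=1$ for the torus.
\end{proof}

\begin{lemma}\label{L:KN}
If $f$ is a quasimode and $1\le K\le c\hbar^{-1/2}$, then $\|f\|_{KN}\lesssim K^{-1/9}+K^{n/2}[f]_K$.
\end{lemma}
\begin{proof}
It suffices to consider a tube $|y|\le\hbar^{1/2}$, $|s|\le r_0$, in Fermi coordinates. Put $L=K^{1/3}$, and let $f_1$ be $f$ times a cutoff to $|y|\le2L\hbar^{1/2}$, $|s|\le2r_0$. Since $g^{jk}=\delta^{jk}+O(|y|^2)$,
\[
(|\hbar D|^2-1)f_1=\hbar L^2G_0+\hbar^{1/2}L^{-1}\hbar D_y\cdot G_1,\qquad\|G_0\|_2+\|G_1\|_2\lesssim1 .
\]
Let $\xi=(\xi',\xi_d)$ be the semiclassical frequency and $\zeta=\hbar^{-1/2}\xi'$. We consider three regions.

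On the region $\big||\xi|^2-1\big|\ge\hbar L^{1/3}(L^2+|\zeta|/L)$, the equation shows that $\hat f_1$ has norm $O(L^{-1/3})$.

The second region is the part of the complement where $|\zeta|\ge L^3$. There $\big||\xi|^2-1\big|\le2\hbar L^{-2/3}|\zeta|$. Split it according to which $|\zeta_j|$ is largest. With the other variables fixed, $\zeta_j$ satisfies $|\zeta_j^2-a|\lesssim L^{-2/3}|\zeta_j|$ for a constant $a$. It therefore lies in a set of measure $O(L^{-2/3})$. By Cauchy-Schwarz in $\zeta_j$ and Plancherel in the other variables, this piece has norm $O(L^{-1/3})$ on the slab $|y_j|\le\hbar^{1/2}$.

The remaining frequencies satisfy $|\xi\mp e_d|\lesssim K\hbar^{1/2}$. Let $\beta_\pm$ be bump functions with disjoint supports, equal to $1$ on these two balls. The bounds just proved apply to $(1-\beta_+-\beta_-)(\hbar D)f_1$. At a point of the tube, $\beta_\pm(\hbar D)f_1$ equals $(\hbar^{1/2}/K)^{-n/2}\ip fe$ for a packet $e$ of scale $K$. The tube has volume $O(\hbar^{n/2})$, which gives the result.
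\end{proof}

\subsection{The critical exponent}
The proof begins with the level set argument used in \cite{So17}, following Bourgain.

\begin{lemma}\label{L:crit}
Let $f=\Psi\Sigma F$ with $\|F\|_2\le1$. For $N\ge1$ and $1\le K\le h^{-1/10}$,
\[
m_N(f)\lesssim\big(K^{-1/9}+K^{n/2}[f]_{\min(NK,h^{-1/2})}\big)^c.
\]
\end{lemma}
\begin{proof}
Write $m=m_N(f)\lesssim1$, $\alpha=\alpha_N$, $v=v_N$ and $p=p_c$.

Suppose first that $NK\ge ch^{-1/2}$. Up to $O(h^\infty)$, $f$ is reproduced in each chart by a compactly supported multiplier in $hD$. Its kernel is $h^{-n/2}$ times a packet of scale $h^{-1/2}$. So $m\le\|f\|_\infty/\alpha\lesssim K^{n/2}[f]_{h^{-1/2}}+h$, which suffices.

Now let $NK<ch^{-1/2}$, and put $r=N^{-2}$, so that $\alpha^2=(hr)^{-n/2}$. There is a set $X$ with
\[
|X|\le v,\qquad|f|\ge m\alpha/4\text{ on }X,\qquad\int_X|f|\ge m\alpha v/4 .
\]
With $\phi=\mathbf 1_Xf/|f|$ this gives $(m\alpha v/4)^2\le\|\Sigma\Psi^*\phi\|_2^2$. Partition $M$ into cells $\mathcal B$ of diameter at most $R=Cm^{-4/n}r$, each within distance $R$ of boundedly many others, and expand the square. By \eqref{kernel}, pairs of cells at distance more than $R$ contribute at most half of the left side if $C$ is large. By \eqref{lorentz} and duality, the other pairs contribute
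\[
\lesssim h^{-2/p}\sum_{\mathcal B}|X\cap\mathcal B|^{2/p'}\le h^{-2/p}\,v\,\max_{\mathcal B}|X\cap\mathcal B|^{1-2/p}.
\]
As $\alpha^2=(hv)^{-2/p}$, some cell has $|X\cap\mathcal B|\gtrsim m^{n+2}v$. Hence some ball $B_0$ of radius $r_0r/2$ has $|X\cap B_0|\gtrsim m^Cv$.

Let $\tilde f=r^{n/2}\psi_0f$, where $\psi_0$ is a cutoff to $2B_0$ which equals $1$ on $B_0$. By \eqref{ball}, $\tilde f$ is a quasimode for $g_r$ with parameter $\hbar=h/r\le c^2K^{-2}$. Indeed $\hbar^2\Delta_{g_r}=h^2\Delta_g$, and each commutator with $\psi_0$ gains a factor $\hbar$. Moreover, $|\tilde f|\gtrsim m\hbar^{-n/4}$ on a set of $g_r$-volume $\gtrsim m^C\hbar^{n/2}$. Lemmas \ref{L:BS} and \ref{L:KN} give
\[
m^C\lesssim\hbar^{\delta(q)}\|\tilde f\|_q\lesssim\big(K^{-1/9}+K^{n/2}[\tilde f]_K\big)^c.
\]
Finally, the pairing of $\tilde f$ with a $g_r$-packet of scale $K$ equals the pairing of $f$ with a $g$-packet of scale $NK$.
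\end{proof}

\begin{proof}[Proof of Proposition \ref{P:atom}]
Let $\|F\|_2=1$. By \eqref{lorentz}, the last seminorm in \eqref{seminorms} is
\[
\lesssim\sup_{N_1\le N\le N_2}m_N(\Psi\Sigma F)^{1-2/p_c}.
\]
This use of \cite{BaS} is from \cite{So17}. Apply Lemma \ref{L:crit} to this seminorm. Apply Lemmas \ref{L:BS} and \ref{L:KN} with $r=1$ to the other two, interpolating with $L^2$ if $q\le2(d+2)/d$. Take $K=\veps^{-C}$ and use $x^c\le\veps+\veps^{1-1/c}x$. By homogeneity we find, for all $F$,
\begin{equation}\label{inverse}
\tn F\le C\veps\|F\|_2+C\veps^{-C}\sup_{k\in\mathcal E}|\ip Fk| .
\end{equation}
Here $\mathcal E$ is the bounded set of all $\Sigma\Psi^*e$, with $e$ a packet of scale in $[N_1,N_2K]$.

By the Hahn-Banach theorem, each $G\in\mathcal K$ lies within $C\veps$ of $C\veps^{-C}$ times the closed absolutely convex hull of $\mathcal E$. By Maurey's sampling argument \cite{Pi}, a point of this hull lies within $O(J^{-1/2})$ of an average of $J$ unimodular multiples of elements of $\mathcal E$. Take $J\approx\veps^{-2C-2}$. Finally, replace each $\Psi^*e$ by a packet and discard those which are negligible.
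\end{proof}

\section{Sharp $L^p$ bounds}\label{S:Lp}
We prove Theorem \ref{T:Lp}. Let $T=c_0|\log h|$. The range of $\Pi_\lambda$ is contained in that of $\Pi_{\lambda,T}$, so our task is to verify \eqref{goal}.

\subsection{Subcritical exponents}
We claim that \eqref{E} implies, with $a=\nu/(20C_1)$,
\begin{equation}\label{late}
|\ip{U_tG}G|\lesssim e^{-at}\qquad\text{for }G\in\mathcal K\text{ and }8\nu^{-1}\log N_2\le t\le T .
\end{equation}
Take $\veps=e^{-at}$ in \eqref{transfer}. The packets have scales at most $e^{\nu t(1/8+1/20)}\le h^{-1/10}$. By Proposition \ref{P:lin} and \eqref{rescaled}, the supremum in \eqref{transfer} is $O(e^{\nu t(1/8+1/20-1/2)})$. Since $\veps^{-2C_1}=e^{\nu t/10}$, the claim follows.

For the first two seminorms in \eqref{seminorms} we have $N_2=1$, and part (a) is proved. By \eqref{mN}, part (a) also controls the contribution to the $L^{p_c}$ norm from $N$ below any fixed constant.

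\subsection{Proof of part (c)}
Take $N_1=1$ and $N_2=\infty$. By \eqref{transfer}, with $\veps$ a small power of $e^{-t}$, it suffices to show that
\[
|\ip{U_t\Sigma e}{\Sigma e'}|\lesssim e^{-ct}\qquad\text{for }t_0+1\le t\le T.
\]
The left side is unchanged if we exchange $e,e'$ and replace $t$ by $-t$. Both alternatives in (c) include \eqref{N}. So Proposition \ref{P:wide} applies if either scale exceeds $h^{-1/10}$, and we assume that neither does.

If $\|B_t\|\gtrsim e^{\nu t}$, take $\Psi=I$ and use Proposition \ref{P:lin} with \eqref{rescaled}.

In the partially hyperbolic case, take a finite microlocal partition of unity near $SM$ subordinate to $\{\mathcal O_+,\mathcal O_-\}$, and let $\Psi$ be one of its members. Then $\rho$ and $\rho'$ lie in a fixed compact subset of the same set $\mathcal O_\pm$. For $\mathcal O_+$, apply Proposition \ref{P:lin} and Lemma \ref{L:PH} to the evolution of $e$ for time $t$. For $\mathcal O_-$, apply them to the evolution of $e'$ for time $-t$.

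This proves \eqref{sharp} at $p_c$. Larger exponents follow from Bernstein's inequality.

\subsection{Proof of part (b)}
Take $\Psi=I$ and $N_*=e^{(C_0+1)T/2}\le h^{-1/100}$. On the range $[N_1,N_2]=[N_*,\infty]$, condition \eqref{N} gives $NN'\|B_\tau\|\gtrsim e^T$ for $t_0\le\tau\le T+1$. Propositions \ref{P:lin} and \ref{P:wide} then give \eqref{goal} as above.

The scales between a large constant and $N_*$ are covered by $O(\log T)$ intervals $[N,N^{1.01}]$. We prove \eqref{goal} uniformly for each of them. Summing in \eqref{mN} then gives the strong type bound. The weak type bound follows too, since $m_N$ varies by a bounded factor on dyadic intervals. By \eqref{late}, we only need to consider
\[
0\le t\le T_1:=\min(T,9\nu^{-1}\log N).
\]
Any error $O(N^{-c})$ is integrable on this interval.

\emph{Exceptional times.} Write $\|\F\|_N=\|S_N^{-1}\F S_N\|$. For $\rho\in SM$, let $\mathcal T(\rho)$ be the $2$-neighborhood of
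\[
\{t\in\RR:\|\F_t(\rho)\|_N\le N^{1/2}\}.
\]
By \eqref{E}, every $t$ in this set has $|t|\lesssim\log N$. If $t<t'$ both belong to it, then $\|\F_{t'-t}(\kappa_t\rho)\|_N\le N$, and so $\|B_{t'-t}(\kappa_t\rho)\|\le N^{-1}$. By \eqref{N}, either $t'-t\le t_0$ or $t'-t\ge C_0^{-1}\log N$. Consequently
\begin{equation}\label{few}
|\mathcal T(\rho)|\lesssim1 .
\end{equation}

\emph{Clusters.} Apply Proposition \ref{P:atom} with $\veps^{-C_1}=N^{0.001}$. Up to an error $O(N^{-c})$, $G$ equals $\Phi=\sum_{i\le J}c_i\Sigma e_i$. Here $e_i$ is a packet at $\rho_i$ with scale $N^{(i)}\in[N,N^{1.02}]$, and $J+\sum|c_i|\lesssim N^{0.001}$.

Join $i$ and $j$ if $\dist(\kappa_\tau\rho_i,\rho_j)\le h^{1/4}$ for some $|\tau|\le N^{-1.99}$, or if this holds with $i,j$ exchanged. We have $\|B_\tau\|\gtrsim|\tau|$ for $|\tau|\le2r_0$. So if $i,j$ are not joined, Proposition \ref{P:lin} at $t=0$ and \eqref{rescaled} give
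\[
|\ip{\Sigma e_i}{\Sigma e_j}|\lesssim N^{-0.005}.
\]
For each connected component $\C$ of this graph, put $\Phi_\C=\sum_{i\in\C}c_i\Sigma e_i$. For any collection of components we then have
\begin{equation}\label{orth}
\Big\|\sum\Phi_\C\Big\|_2^2=\sum\|\Phi_\C\|_2^2+O(N^{-0.003}).
\end{equation}
In particular, $\sum_\C\|\Phi_\C\|_2^2\lesssim1$.

Choose a representative $\rho_\C$ of each component. If $i\in\C$, then $\rho_i$ is within $CJh^{1/4}$ of $\kappa_{s_i}\rho_\C$ for some $|s_i|\lesssim N^{-1.98}$. Thus, in suitable frames and for $|\tau|\le T+1$,
\[
\F_\tau(\rho_i)=\F_{\tau+s_i}(\rho_\C)\F_{s_i}(\rho_\C)^{-1}+O(h^{1/5}),\qquad\|\F_{s_i}(\rho_\C)\|_N\lesssim N^{0.02}.
\]
Suppose that $|t|\le T$ and $t\notin\mathcal T(\rho_\C)$. Then for $i\in\C$, any $j$, and $|\tau-t|\le2r_0$,
\[
\|S_{N^{(j)}}^{-1}\F_\tau(\rho_i)S_{N^{(i)}}\|\gtrsim N^{0.5-0.06}.
\]
Proposition \ref{P:lin} gives $|\ip{U_t\Sigma e_i}{\Sigma e_j}|\lesssim N^{-0.22}$.

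\emph{Conclusion.} Let $\Phi^t$ be the sum of those $\Phi_\C$ with $t\in\mathcal T(\rho_\C)$. Applying the last bound at times $t$ and $-t$, we find
\[
\ip{U_t\Phi}\Phi=\ip{U_t\Phi^t}{\Phi^{-t}}+O(N^{-1/5}).
\]
By \eqref{orth} and \eqref{few},
\[
\int_0^{T_1}|\ip{U_tG}G|\,dt\lesssim1+\int_{-T_1}^{T_1}\|\Phi^t\|_2^2\,dt\lesssim1+\sum_\C|\mathcal T(\rho_\C)|\,\|\Phi_\C\|_2^2\lesssim1.\qquad\qed
\]

\section{Closed geodesics}\label{S:iff}
We prove Theorem \ref{T:iff}. By Lemma \ref{L:BS} and interpolation, a gain in the $KN$ norm gives a gain for all $2<p<p_c$. By Bernstein's inequality, a gain at $p_c$ gives a gain at $\infty$. Two implications remain.

\subsection{Sufficiency}
Assume the geometric condition in (a), or the conditions in (b), and suppose that the corresponding gain in $KN$ or $L^{p_c}$ fails. Use \eqref{inverse} with a small fixed $\veps$, together with \eqref{mN} in case (b). We obtain $h_j\to0$, $T_j\to\infty$, normalized $f_j$ in the range of $\Pi_{\lambda_j,T_j}$, and packets $e_j$ at $\rho_j$ of scale $N_j$, such that $|\ip{f_j}{e_j}|\gtrsim1$.

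In case (a) the $N_j$ are bounded. In case (b) we have $\theta_j=N_jh_j^{1/2}\to0$, because
\[
|\ip{f_j}{e_j}|\lesssim\theta_j^{-n/2}h_j^{n/2}\|f_j\|_\infty
\]
and \eqref{sogge} is improvable at $\infty$. Pass to a subsequence along which $\rho_j\to\rho$ and one of the three cases below holds. Put
\[
\Xi(t)=\limsup_j|\ip{U_t\Sigma e_j}{\Sigma e_j}|\lesssim1 .
\]
By \eqref{TT} and Fatou's lemma, $T^{-1}\int_0^T\Xi\gtrsim1$ for all $T\ge1$. We reach a contradiction by showing that $\Xi(t)\to0$ as $t\to\infty$.

Proposition \ref{P:lin} and Lemma \ref{L:wide} show that $\Xi(t)=0$ unless $\kappa_\ell\rho=\rho$ for some $\ell$ with $|\ell-t|\le2r_0$. In the lemma, we use that $Z$ otherwise avoids a fixed neighborhood of $\omega_0$ for each fixed $L$. So suppose that such an $\ell$ exists. It is unique, and the matrices below are taken at $\rho$.

\emph{Case 1: $N_j$ is bounded.} Proposition \ref{P:lin} gives $\Xi(t)\lesssim\|\F_\ell\|^{-1/2}$. By the Jordan form, the powers of a symplectic matrix either are bounded or tend to infinity in norm. The geodesic is not stable, so $\Xi(t)\to0$.

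\emph{Case 2: $N_j\to\infty$ and $N_j\le h_j^{-1/10}$.} By Proposition \ref{P:lin} and \eqref{rescaled}, $\Xi(t)=0$ if $B_\ell\ne0$. If $B_\ell=0$, then $A_\ell=D_\ell^{-T}$, and we obtain
\begin{equation}\label{Dbound}
\Xi(t)\lesssim\big(\|D_\ell\|+\|D_\ell^{-1}\|\big)^{-1/3}.
\end{equation}

\emph{Case 3: $N_j\ge h_j^{-1/10}$.} We obtain the same conclusions from Lemma \ref{L:wide}. If $B_\ell\ne0$, apply \eqref{slab} to the caps near $\omega_0$ and let $L\to\infty$. This gives $\Xi(t)=0$.

If $B_\ell=0$, fix $R,L$ and consider displacements $|v|\le R\theta_j$ of the initial direction. In Fermi coordinates along the geodesic through $\rho_j$, the direction of arrival is displaced by $D_\ell v+o(\theta_j)$. For directions in $Z$, it follows that $D_\ell v$ lies in a ball of radius $O(L\theta_j)$. So $v$ lies in a slab of width $O(L\theta_j/\|D_\ell\|)$. Letting $j\to\infty$ and then $R\to\infty$ gives
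\[
\Xi(t)\lesssim L^{-1}+(L/\|D_\ell\|)^{1/2}.
\]
Take $L=1+\|D_\ell\|^{1/3}$. The same argument at time $-t$ gives the bound with $D_\ell^{-1}$, so \eqref{Dbound} holds.

In Cases 2 and 3, the periods $\ell$ with $B_\ell=0$ form a discrete subgroup of $\RR$. The geodesic is not focally stable, so the Jordan form shows that $\|D_\ell\|+\|D_\ell^{-1}\|\to\infty$ along this subgroup. Again $\Xi(t)\to0$.

\subsection{Necessity}
Suppose that $\kappa_\ell\rho=\rho$, and let $\mathcal P$ be the Poincar\'e map, written in a single frame at $\rho$.

If $\mathcal P$ has bounded powers, it is symplectically conjugate to an orthogonal matrix. Then $\widehat{\mathcal P}u_0=e^{i\beta}u_0$ for a Gaussian $u_0$ and some $\beta\in\RR$. In this case take $N=1$.

In the focally stable case, $\widehat{\mathcal P}u=e^{i\beta}e^{i\mathfrak q}\,u\circ A^{-1}$, where $\mathfrak q$ is a real quadratic form and $A$ preserves a positive definite form. Let $u_0$ be the Gaussian of the latter form, and take $N=h^{-1/20}$. Then $\widehat S_N^{-1}\widehat{\mathcal P}\widehat S_Nu_0=e^{i\beta}u_0+O(N^{-2})$ in $L^2$.

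In both cases let $e$ be the packet at $\rho$ of scale $N$ with profile $u_0(z')e^{-z_d^2}$, suitably cut off. Proposition \ref{P:par} and a direct calculation give
\[
\|e^{-i\ell P}e-e^{i\beta}e\|_2\lesssim h^c\|e\|_2,\qquad\|(P-\lambda)e\|_2\lesssim w^{-1}\|e\|_2,\qquad\|e\|_2^2\approx w^{-1}.
\]
So half of the spectral measure of $e$ lies in $O(w^{-1})$ intervals of length $O(h^c)$, all within $O(w^{-1})$ of $\lambda$. Hence $\|\Pi_{\lambda',T}e\|_2\gtrsim1$ for some $\lambda'\approx\lambda$ and $T\approx h^{-c}$.

Put $r=r_0N^{-2}$ and $\phi=r^{-1}\int_0^re^{it(\lambda'-P)}e\,dt$. Then $\|\Pi_{\lambda',T}\phi\|_2\gtrsim1$ as well. The matrices $S_N^{-1}\F_tS_N$ are bounded for $0\le t\le r$. So by Proposition \ref{P:par}, up to a negligible error,
\[
|\phi|\lesssim r^{-1}w^{-n/2}\langle y/w\rangle^{-2d}\langle s/r\rangle^{-2},\qquad\|\phi\|_{p'}\lesssim r^{-1/p}w^{n(\frac12-\frac1p)}.
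\]
The last quantity is $O(h^{\delta(p)})$ if $N=1$ and $2<p\le p_c$, and also if $p=p_c$ and $N$ is arbitrary. By duality, $\|\Pi_{\lambda',T}\|_{2\to p}\gtrsim\lambda^{\delta(p)}$ in these cases. Thus \eqref{sogge} is not improvable, and the proof of Theorem \ref{T:iff} is complete.\qed

\end{document}
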